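\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{ques}[subsection]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\tens}{\otimes}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Kos}{Kos}

\begin{document}

\title{The Adams--Novikov filtration of the stable stems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a polynomial lower bound, at every prime, for the vanishing curve
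of the Adams--Novikov $E_\infty$-term of the sphere. At the prime $2$, all
but a vanishing fraction of the rank of the first $n$ stable stems lies in
filtration greater than $n^{1/5}$. Hopkins and Smith conjectured that the
curve is $n^{1/2+o(1)}$. In motivic terms, our result bounds from below the
weight at which the stable stems become entirely exotic. The main tool is an
approximate realization theorem for modules over the homology of a free
$\E_3$-algebra. It also determines the logarithm of the total $2$-rank of
the first $n$ stems to within a factor of two.
\end{abstract}

\maketitle

\section{Introduction}

The motivic stable homotopy groups over $\C$ contain two kinds of elements.
Some realize to nonzero classes in topology. Others, such as $\eta^4$, are
exotic: their realizations vanish. The calculations of Dugger and Isaksen
\cite{DI} exhibit both kinds, and they raise the question of how far the
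first kind extends in the direction of increasing weight. This turns out to
be a classical question. An element of the $k$-stem lifts to motivic weight
$w$ precisely when its Adams--Novikov filtration is at least $2w-k$; see
Section~\ref{se:motivic}.

Fix a prime $p$, let $\pi_k$ be the $p$-local $k$-stem, and let $F^s\pi_k$
be its Adams--Novikov filtration. The \textbf{vanishing curve} is the
function
\[ g(n)=\max\{\,s \mid F^s\pi_k\neq 0 \text{ for some } k\leq n\,\}. \]
The nilpotence theorem \cite{DHS} implies that $g(n)=o(n)$. Hopkins and
Smith conjectured that $g(n)=n^{1/2+o(1)}$; both statements are discussed in
\cite[Section 2]{Bu}.

Lower bounds require classes that survive to $E_\infty$ in high filtration,
and these are hard to find. The $E_2$-term has classes whose filtration is
proportional to the stem, but the nilpotence theorem eventually removes them.
Each Greek letter family lies on a single horizontal line. We know of no
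earlier lower bound for $g(n)$, at any fixed prime, that is a positive power
of $n$.

\medskip

Our goal is to prove such a bound, and to show that high filtration is
typical. For $0<\theta\leq 1$ put
\[ \rho(n)=\sum_{k\leq n}\rank \pi_k, \qquad
\rho_\theta(n)=\sum_{k\leq n}
\rank\bigl(\pi_k/F^{\lfloor n^\theta\rfloor+1}\pi_k\bigr). \]
Thus $\rho_\theta(n)$ counts the classes of filtration at most $n^\theta$.
Let
\[ \theta_2=1-(1/2)^{1/3}=0.206\ldots, \qquad
\theta_p=1-(3/4)^{1/3}=0.091\ldots \quad (p \text{ odd}). \]

\begin{thm}
\label{th:main}
Let $0<\theta<\theta_p$. There is a constant $\delta>0$ such that
\[ \rho_\theta(n)\leq \exp(-\delta\log^3 n)\,\rho(n) \]
for all large $n$. In particular, $g(n)>n^{\theta}$ for all large $n$.
\end{thm}

The proof compares two estimates at the level of their leading constants.
Put $\kappa_2=1/12$, and put $\kappa_p=1/6$ for $p$ odd.

\begin{thm}
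\label{th:count}
Write $L=\log_p n$. Then
\begin{enumerate}
\item[(a)] $\log_p\rho(n)\geq \frac{1}{24}L^3-O(L^2\log L)$.
\item[(b)] $\log_p\rho_\theta(n)\leq
\kappa_p\bigl(1-(1-\theta)^3\bigr)L^3+O(L^2)$ for each $0<\theta\leq 1$.
\end{enumerate}
\end{thm}

Theorem~\ref{th:main} follows at once, because $\theta<\theta_p$ is exactly
the condition that the constant in (b) be less than $1/24$. Since
$\rho_1=\rho$, we also find at the prime $2$ that
\[ \frac{1}{24}\leq\liminf_n\frac{\log_2\rho(n)}{(\log_2 n)^3}
\leq\limsup_n\frac{\log_2\rho(n)}{(\log_2 n)^3}\leq\frac{1}{12}. \]

The closest earlier work is that of Burklund \cite{Bu}. He proved the upper
bound $\frac16L^3$ for $\log_p\rho(n)$ using the May $E_1$-term, and he
conjectured that $L^3$ is the true order of growth. Assuming conjectures of
Mahowald, Ravenel, and Shick \cite{MRS} about telescopic homotopy groups, he
obtained a lower bound with constant $2/75$. Part (a) is unconditional and
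has a larger constant. At odd primes, part (b) is Burklund's count with the
filtration kept in view. At $p=2$ we halve that count by using the first May
differential.

\medskip

Here is the idea behind part (a). If a spectrum has far more homotopy than it
has cells, then the sphere must have a great deal of homotopy. We build such
spectra from graded modules over the free $\E_3$-algebra $R$ on one
generator. The homology of a module is the $E_1$-term of a spectral sequence
for the homotopy of the associated spectrum. As with the motivic weight in
\cite{DI}, the extra grading spreads out the groups, and for suitable modules
there is no room for differentials. The use of triple loop spaces and of
sparseness in this way goes back to \cite{MRS}. For the module $R$ itself,
the spectral sequence is essentially that of Hill and Lawson \cite{HL}.

It is easy to write down a suitable module $K$ in algebra. The difficulty is
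to realize it, and the new step is to avoid doing so. We construct an
$R$-module whose homology is at least half made of copies of $K$. In a tensor
power of this module the remainder becomes exponentially small, while the
range of degrees grows only linearly. The observation that tensor powers
suppress a non-free part is borrowed from modular representation theory; see
\cite{BS}, and compare Smith's construction of finite complexes
\cite[Appendix C]{R2}.

\begin{remark}
We do not prove the Hopkins--Smith conjecture. Our exponents fall short of
$1/2$, and we give no new upper bound for $g$. Also, our estimates concern
the first $n$ stems together. They do not identify a particular stem or a
particular class.
\end{remark}

\subsection{Organization of the paper}
Section~\ref{se:back} collects the facts that we need about $R$, and
Section~\ref{se:weight} sets up the spectral sequence. The approximate
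realization theorem is proved in Section~\ref{se:approx}. We apply it in
Section~\ref{se:lower} to obtain Theorem~\ref{th:count}(a).
Section~\ref{se:May} contains the proof of Theorem~\ref{th:count}(b), and it
is independent of the preceding sections. We return to motivic homotopy
groups in Section~\ref{se:motivic}.

\subsection{Notation and terminology}
\label{se:notation}
Spectra are $p$-local, and we work in the $\infty$-category of spectra.
\begin{enumerate}
\item $S$ is the sphere, $H$ is the mod $p$ Eilenberg--Mac Lane spectrum,
and $H_*$ is mod $p$ homology.
\item The rank of a finitely generated $\Z_{(p)}$-module $B$ is $\dim B/p$.
It is subadditive in exact sequences, and it cannot increase on passage to a
subquotient.
\item A graded spectrum $M$ is a sequence of spectra $M_w$ for $w\geq 0$. We
call $w$ the \textbf{weight}. It is unrelated to the motivic weight.
\item A class of degree $k$ and weight $w$ has \textbf{codegree} $2w-k$.
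\item For a graded $H$-module $V$, the total dimension of $\pi_*V$ is $|V|$.
\item An object is \textbf{built from} a list of objects if it has a finite
filtration with those objects as its layers.
\end{enumerate}
A bounded below spectrum of finite type has a minimal cell structure, with
one cell for each element of a basis of its mod $p$ homology. All skeleta
refer to such a structure.

\section{Background}
\label{se:back}

Let $R$ be the free $\E_3$-algebra in graded spectra on a class $u$ of degree
$0$ and weight $1$. Then $R_0=S$, and $R_w$ is the suspension spectrum of the
space of unordered configurations of $w$ points in $\mathbb{R}^3$, with a
disjoint basepoint. We write $\cR=H\tens R$. Modules are graded left modules
unless we say otherwise.

\subsection{The homology of $R$}
Consider classes with the following weights and codegrees, where $i\geq 0$ in
the first column, and $i\geq1$ and $j\geq 0$ in the other two:
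\[
\begin{array}{l|ccc}
 & u_i & h_{i,j} & b_{i,j}\\ \hline
\text{weight} & p^i & p^{i+j} & p^{i+j+1}\\
\text{codegree} & 2 & 2p^j+1 & 2p^{j+1}+2.
\end{array}
\]
The next result is a special case of the calculation of the homology of free
$\E_n$-algebras in \cite[Chapter III]{CLM}. Here $u_i$ comes from $u$ by
iterating the top $\E_3$ operation, and the $h_{i,j}$ and $b_{i,j}$ come from
$h_{i,0}$ by $\E_2$ operations.

\begin{thm}[Cohen]
\label{th:cohen}
For $p$ odd, $H_*R$ is the free graded commutative algebra on the classes
$u_i$, $h_{i,j}$, and $b_{i,j}$. For $p=2$ it is the polynomial algebra on
the $u_i$ and $h_{i,j}$, and we set $b_{i,j}=h_{i,j}^2$. Let $A_i$ be the
free $\E_2$-$H$-algebra on $h_{i,0}$. Then $\pi_*A_i$ maps isomorphically
onto the subalgebra generated by the $h_{i,j}$ and $b_{i,j}$ for $j\geq 0$.
\end{thm}

Every generator has codegree at least $2$. So for $w\geq1$, the finite
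spectrum $R_w$ has cells only in dimensions at most $2w-2$.

Let $B_{i,j}$ be the cobar construction on the $\F_p$-coalgebra dual to
$\F_p[\gamma]/\gamma^p$, where the class dual to $\gamma$ has weight
$p^{i+j}$ and degree $2p^j(p^i-1)$. We regard it as an $\E_1$-$H$-algebra.
Its homotopy is $\Ext_{\F_p[\gamma]/\gamma^p}(\F_p,\F_p)$. This is free over
a polynomial ring $\F_p[b]$ on classes $1$ and $h$, where $h$ and $b$ have
the bidegrees of $h_{i,j}$ and $b_{i,j}$. Let $H[u_i]$ be the free
$\E_1$-$H$-algebra on $u_i$.

\begin{lemma}
\label{le:tensor}
There is an equivalence of graded $\E_1$-$H$-algebras
\[ \cR\simeq\bigotimes_{i\geq0}H[u_i]\ \tens\bigotimes_{i\geq1,\,j\geq0}
B_{i,j}, \]
with tensor products over $H$.
\end{lemma}

\begin{proof}
Since $\cR$ is an $\E_2$-algebra, its multiplication is a map of
$\E_1$-algebras. So the maps $H[u_i]\ra\cR$ and $A_i\ra\cR$ assemble into an
$\E_1$-map from their tensor product. It is an equivalence by
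Theorem~\ref{th:cohen}.

The bar construction on $A_i$ is the free $\E_1$-algebra on a class of weight
$p^i$ and degree $2(p^i-1)$. This class is primitive. The dual of the bar
construction therefore has a divided power algebra as its homotopy. The dual
is formal, because its degrees are proportional to its weights, and this
forces all higher $A_\infty$ operations to vanish. A divided power algebra is
a tensor product $\bigotimes_j\F_p[\gamma_j]/\gamma_j^p$. Bar--cobar duality
for weight-connected algebras now gives $A_i\simeq\bigotimes_jB_{i,j}$.
\end{proof}

\subsection{Three maps out of $R$}
By freeness, there are $\E_3$-maps
\[ \epsilon\colon R\ra S,\qquad \phi\colon R\ra S,\qquad
\Delta\colon R\ra R^{\tens C}\quad(C\geq1). \]
The first sends $u$ to $0$, and the second sends $u$ to $p$. The third sends
$u$ to the sum of the $C$ copies of $u$. The maps $\epsilon$ and $\Delta$
preserve weights, while $\phi$ is defined after summing over all weights.
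Freeness also gives the following two facts.
\begin{enumerate}
\item The maps $\cR\ra H$ induced by $\epsilon$ and $\phi$ are homotopic.
\item Following $\Delta$ by $\epsilon$ on all but one factor gives a map
homotopic to the identity.
\end{enumerate}

\begin{thm}[Hopkins--Mahowald]
\label{th:HM}
Let $R$ act on the left-hand sphere through $\phi$ and on the right-hand
sphere through $\epsilon$. Then $S\tens_RS\simeq H$.
\end{thm}

\begin{proof}
We reduce to the usual form of the theorem. As an ungraded algebra, $R$ is
also free on $1-u$. So $R=\Sigma^\infty_+G$, where $G$ is the free
$\E_3$-monoid on one point and that point represents $1-u$. The point acts on
the two spheres by the units $1-p$ and $1$. Hence $S\tens_RS$ is the Thom
spectrum of the double loop map $BG=\Omega^2S^3\ra BGL_1(S)$ determined by
$1-p$. This Thom spectrum is $H$, by the theorem of Mahowald for $p=2$ and of
Hopkins for $p$ odd \cite{Mah,AB}.
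\end{proof}

\section{The weight spectral sequence}
\label{se:weight}

For an $R$-module $M$, define an ordinary spectrum
\[ X(M)=S\tens_RM, \]
where $R$ acts on $S$ through $\phi$. The part of $M$ in weights at least $w$
is a submodule. The layers of this filtration are the spectra $M_w$, and $R$
acts on each layer through $\epsilon$. By Theorem~\ref{th:HM}, $X(M)$ has a
filtration with layers $H\tens M_w$. We only use modules with finitely many
nonzero weights, so we obtain a convergent spectral sequence
\[ E_1=H_*M\ \Longrightarrow\ \pi_*X(M). \]
Its differentials raise the weight and lower the degree by one.

For an $\cR$-module $V$, let
\[ t_n(V)=\sum_{k\leq n}\dim\pi_k(H\tens_{\cR}V), \]
where we sum over all weights. This function is subadditive in cofiber
sequences. Since $\phi$ and $\epsilon$ agree after tensoring with $H$, we
have $H\tens X(M)\simeq H\tens_\cR(H\tens M)$. Thus $t_n(H\tens M)$ is the
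number of cells of $X(M)$ of dimension at most $n$.

\begin{prop}
\label{pr:sparse}
Let $M$ be an $R$-module whose underlying spectrum is finite, and let
$q\geq1$. Suppose that $H_*M$ is concentrated in degrees between $0$ and $n$,
in weights divisible by $q$, and in codegrees lying in an interval of length
less than $2q$. Then
\[ \dim H_*M\leq\rho(n)\cdot t_n(H\tens M). \]
\end{prop}

\begin{proof}
If $w<w'$, then every degree that occurs in $H_*M_w$ is less than every
degree that occurs in $H_*M_{w'}$. So the spectral sequence has no
differentials and no extensions, and $\pi_kX(M)\cong H_kM$ for all $k$.

The spectrum $X(M)$ is connective and of finite type. Its homotopy in degrees
at most $n$ is a quotient of the homotopy of its $n$-skeleton. Each cell of
that skeleton contributes at most $\rho(n)$ to the total rank in these
degrees.
\end{proof}

\section{Approximate realization}
\label{se:approx}

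Proposition~\ref{pr:sparse} calls for an $R$-module. In this section we show
that an $\cR$-module is nearly as good. Let $\alpha(d)$ be the dimension of
the dual Steenrod algebra $A_*$ in degrees at most $d$.

\begin{thm}
\label{th:approx}
Let $K$ be an $\cR$-module with $0<|K|<\infty$. Suppose that $\pi_*K$ is
concentrated in non-negative degrees, in codegrees between $0$ and $c$, and
in weights that are divisible by $q$ and at most $W$. Let $d\geq0$, $C\geq1$,
and $n$ be integers such that
\[ \alpha(d+c)\leq2\alpha(d),\qquad 2^C\geq|K|,\qquad C(c+d)<2q,\qquad
n\geq C(2W+d). \]
Then
\[ \rho(n)\geq\frac{|K|}{t_n(K)+t_n(H)}. \]
\end{thm}

We begin by showing that skeleta can be taken in the category of $R$-modules.

\begin{lemma}
\label{le:skeleton}
Let $Z$ be an $R$-module such that each $Z_w$ is bounded below and of finite
type, and let $d$ be an integer. There is a map of $R$-modules $M\ra Z$ such
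that $M_w\ra Z_w$ is the inclusion of the $(2w+d)$-skeleton for every $w$.
\end{lemma}

\begin{proof}
We construct modules $M^{(w)}$ over $Z$ with two properties. First, $M^{(w)}$
has the required form in weights less than $w$. Second, it is built from free
modules $R\tens D_v$ for $v<w$, where $D_v$ is a finite spectrum in weight
$v$ with cells of dimension at most $2v+d$. Start with $M^{(0)}=0$.

Let $\Lambda$ be the weight $w$ part of $M^{(w)}$. It is built from the
spectra $R_{w-v}\tens D_v$, so its cells have dimension at most $2w+d-2$. The
map $\Lambda\ra Z_w$ therefore factors through the $(2w+d)$-skeleton $Y$ of
$Z_w$. The cofiber $D_w$ of $\Lambda\ra Y$ has cells of dimension at most
$2w+d$. Place $\Lambda$ and $Y$ in weight $w$, and define $M^{(w+1)}$ to be
the pushout of
\[ R\tens Y\longleftarrow R\tens\Lambda\longrightarrow M^{(w)}. \]
This module maps to $Z$. It agrees with $M^{(w)}$ in weights less than $w$,
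it equals $Y$ in weight $w$, and it has the second property. Let $M$ be the
colimit.
\end{proof}

For the rest of the section we adopt the hypotheses of
Theorem~\ref{th:approx}. Regard $K$ as an $R$-module, and apply
Lemma~\ref{le:skeleton} to obtain $M\ra K$. The underlying spectrum of $M$ is
finite and connective. Its weights are divisible by $q$ and at most $W$, and
its homology lies in codegrees between $-d$ and $c$. Write $V$ for the
$\cR$-module $H\tens M$.

\begin{lemma}
\label{le:half}
There is a cofiber sequence of connective $\cR$-modules $J\ra V\ra N$ such
that
\begin{enumerate}
\item[(a)] $N$ is built from $|N|/|K|$ non-negative suspensions of $K$.
\item[(b)] $|V|=|J|+|N|$ and $|J|\leq|V|/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cA=H\tens H$, with units $\eta_L$ and $\eta_R$. For an $\cA$-module
$E$, form the $(\cA\tens R)$-module $E\tens_HK$ using $\eta_R$. Restrict it to
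an $\cR$-module along $\eta_L$, and call the result $\Phi(E)$. The functor
$\Phi$ is exact, and $\pi_*\Phi(E)=\pi_*E\tens\pi_*K$. Moreover, $\Phi(\cA)$
is the $\cR$-module $H\tens K$ obtained by extending scalars from the
$R$-module $K$.

Let $N=\Phi(\tau_{\leq d}\cA)$. The Postnikov layers of $\cA$ are sums of
suspensions of $H$, on which $\cA$ acts through its multiplication
$\cA\ra H$. Both units are sections of the multiplication, so
$\Phi(H)\simeq K$. This proves (a), and it shows that $|N|=\alpha(d)|K|$.

Let $J$ be the fiber of the composite $V\ra H\tens K=\Phi(\cA)\ra N$. Inside
$A_*\tens\pi_*K$, the subspace $\pi_*V$ is spanned by the tensors $a\tens x$
for which the degree of $a$ is at most $d+e$, where $e$ is the codegree of
$x$. The quotient $\pi_*N$ has a basis of tensors for which the degree of $a$
is at most $d$. Since $0\leq e\leq c$, the map $\pi_*V\ra\pi_*N$ is
surjective, and its kernel has dimension at most
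\[ \bigl(\alpha(d+c)-\alpha(d)\bigr)|K|\leq\alpha(d)|K|=|N|. \]
This proves (b), and it shows that $J$ is connective.
\end{proof}

Now make $M^{\tens C}$ into an $R$-module by restricting along $\Delta$. The
associated $\cR$-module is the $C$-fold tensor power $V^{\tens C}$ over $H$.

\begin{lemma}
\label{le:amplify}
We have
\[ t_n(V^{\tens C})\leq|V|^C\left(\frac{t_n(K)}{|K|}+
\frac{t_n(H)}{2^C}\right). \]
\end{lemma}

\begin{proof}
As a module over $\cR^{\tens C}$, the tensor power $V^{\tens C}$ is built
from $J^{\tens C}$ and the modules
\[ J^{\tens s}\tens N\tens V^{\tens(C-s-1)}\qquad(0\leq s<C). \]
The dimensions of these layers add up to $|V|^C$. Filtering by weight shows
that $J$ and $V$ are built from $|J|$ and $|V|$ shifts of the trivial module
$H$. Apply these filtrations to every factor $J$ or $V$, and apply
Lemma~\ref{le:half}(a) to $N$. Each resulting layer is a shift of either
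$H\tens\cdots\tens H$ or $H\tens\cdots\tens K\tens\cdots\tens H$. By the
counit property of $\Delta$, these restrict to the $\cR$-modules $H$ and $K$.

Thus $V^{\tens C}$ is built from $|J|^C\leq2^{-C}|V|^C$ shifts of $H$ and at
most $|V|^C/|K|$ shifts of $K$. Every shift is by a non-negative degree, so
it does not increase $t_n$. The result follows by subadditivity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:approx}]
The homology of $M^{\tens C}$ has dimension $|V|^C$. It lies in weights
divisible by $q$, in codegrees between $-Cd$ and $Cc$, and in degrees between
$0$ and $C(2W+d)$. So Proposition~\ref{pr:sparse} applies. Together with
Lemma~\ref{le:amplify} and the inequality $2^C\geq|K|$, it gives
\[ |V|^C\leq\rho(n)\,|V|^C\,\frac{t_n(K)+t_n(H)}{|K|}. \qedhere \]
\end{proof}

\section{A large sparse module}
\label{se:lower}

We now choose $K$. Let $r$ be a large integer, and put
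\[ m=r+\lceil10\log_pr\rceil,\qquad q=p^m. \]
Call a pair $(i,j)$ \textbf{active} if $0\leq j<r$ and $i+j=m+y$ for some
$0\leq y<r$. There are $r^2$ active pairs, and they all have $i\geq1$. For an
active pair, put
\[ k(i,j)=r-\max(j,y). \]
Let $K_{i,j}$ be the cofiber of right multiplication by $b^{p^{k(i,j)}}$ on
$B_{i,j}$. This is a left $B_{i,j}$-module with two cells. Its homotopy has
basis $h^\varepsilon b^e$, for $\varepsilon\in\{0,1\}$ and
$0\leq e<p^{k(i,j)}$.

Use Lemma~\ref{le:tensor} to define an $\cR$-module $K$ as a tensor product.
We take $K_{i,j}$ for each active pair, and we take the trivial module $H$
for every other tensor factor of $\cR$.

\begin{lemma}
\label{le:K}
For $r$ large, the module $K$ has the following properties.
\begin{enumerate}
\item[(a)] $p^{r^3/3}\leq|K|\leq2^{r^4}$.
\item[(b)] $\pi_*K$ lies in non-negative degrees, in codegrees between $0$
and $c=4r^2p^{r+1}$, and in weights that are divisible by $q$ and at most
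$W=r^2p^{m+r+1}$.
\item[(c)] Both $t_n(K)$ and $t_n(H)$ are at most $p^{(L+1)^2}$, where
$L=\log_pn$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), note that $|K|=2^{r^2}p^{\sigma}$, where
\[ \sigma=\sum_{0\leq j,y<r}\bigl(r-\max(j,y)\bigr)=\sum_{t=1}^rt^2. \]
This lies between $r^3/3$ and $r^3$.

For (b), write $k=k(i,j)$. The weights of $K_{i,j}$ are divisible by
$p^{i+j}$, and hence by $q$. They are at most
$p^{k+i+j+1}\leq p^{m+r+1}$, because $k\leq r-y$. Its codegrees are
non-negative and at most $p^k(2p^{j+1}+2)\leq4p^{r+1}$, because $k\leq r-j$.
Now sum over the active pairs.

For (c), the homotopy of $H\tens_\cR K$ is a tensor product with one factor
for each $u_i$ and one for each pair $(i,j)$. The factors for $u_i$ and for
active pairs have dimension $2$, and the others have dimension $p$. Each
factor has one class in degree $0$. Its other classes have degree at least
$p^i$ in the case of $u_i$, and at least $p^{i+j}$ in the case of $(i,j)$. So
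at most $(L+1)^2$ factors contribute in degrees at most $n$. The same
argument applies to $H\tens_\cR H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:count}(a)]
Given $n$, let $r$ be the largest integer such that $r^{17}p^{2r}\leq n$.
Then $r=L/2-O(\log L)$. We check the hypotheses of Theorem~\ref{th:approx}
for large $n$, using the module $K$ and the numbers $c$ and $W$ above.

The algebra $A_*$ has $O(\log t)$ generators in degrees at most $t$, so
$\log\alpha(t)=O(\log^2t)$. Hence $\alpha(r^3c)=\exp(O(r^2))<2^{r^3}$. The
sequence
\[ 1=\alpha(0),\ \alpha(c),\ \alpha(2c),\ \ldots,\ \alpha(r^3c) \]
therefore cannot more than double at every step. So there is an integer
$d\geq0$ with $c+d\leq r^3c$ and $\alpha(d+c)\leq2\alpha(d)$.

Take $C=r^4$, so that $2^C\geq|K|$. We have
$r^{10}p^r\leq q\leq r^{10}p^{r+1}$. For large $r$ it follows that
\[ C(c+d)\leq4r^9p^{r+1}<2q \]
and
\[ C(2W+d)\leq2r^6p^{m+r+1}+2q\leq4p^2r^{16}p^{2r}\leq n. \]
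Theorem~\ref{th:approx} and Lemma~\ref{le:K} now give
\[ \log_p\rho(n)\geq\frac{r^3}{3}-(L+1)^2-1=\frac{L^3}{24}-O(L^2\log L).
\qedhere \]
\end{proof}

\section{The May spectral sequence and classes of low filtration}
\label{se:May}

Let $P=\F_p[t_1,t_2,\ldots]$ be the Hopf algebra $BP_*BP/(p,v_1,v_2,\ldots)$,
and write $\Ext_P$ for $\Ext_P(\F_p,\F_p)$. At $p=2$, this Hopf algebra is
the dual Steenrod algebra with its degrees doubled. The goal of this section
is the following estimate, from which Theorem~\ref{th:count}(b) follows
easily.

\begin{prop}
\label{pr:ExtP}
Let $1\leq\gamma\leq\ell$ be integers. Then
\[ \log_p\sum_{s<p^\gamma,\ t<p^{\ell+1}}\dim\Ext_P^{s,t}\ \leq\
\kappa_p\bigl(\ell^3-(\ell-\gamma)^3\bigr)+O(\ell^2), \]
where the implied constant is independent of $\gamma$.
\end{prop}

\begin{proof}[Proof for $p$ odd]
The May spectral sequence \cite[Section 3.2]{R1} bounds $\Ext_P$ by the
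tensor product of an exterior algebra and a polynomial algebra. Each has one
generator for every pair $i\geq1$, $j\geq0$. Put $a=i+j$. The exterior
generator has $t\geq p^a$, and the polynomial generator has $s=2$ and
$t\geq p^{a+1}$. In our range only the pairs with $a\leq\ell$ occur, and the
exponent of a polynomial generator is less than $p^{\min(\gamma,\ell-a)}$.
There are $a$ pairs for each value of $a$. So the logarithm of the number of
monomials is at most
\[ \sum_{a\leq\ell}a\min(\gamma,\ell-a)+O(\ell^2)
=\sum_{k=1}^{\gamma}\frac{(\ell-k)^2}{2}+O(\ell^2). \]
The last sum is at most $\frac16(\ell^3-(\ell-\gamma)^3)$.
\end{proof}

At $p=2$ the first May differential imposes the equations of a variety of
square-zero matrices. We need to know its dimension.

\begin{lemma}
\label{le:squarezero}
Over an algebraically closed field, the variety of strictly upper triangular
$e\times e$ matrices with square zero has dimension at most $e^2/4$.
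\end{lemma}

\begin{proof}
We show by induction on $e$ that the locus of rank $f$ has dimension at most
$f(e-f)$. Such a matrix consists of a square-zero block $Y'$ of size $e-1$
and a last column in the kernel of $Y'$. If $Y'$ has rank $f$, then the column
lies in the image of $Y'$, and we get dimension at most
$f(e-1-f)+f=f(e-f)$. If $Y'$ has rank $f-1$, then its kernel has dimension
$e-f$, and we get at most $(f-1)(e-f)+(e-f)=f(e-f)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:ExtP} for $p=2$]
The May $E_1$-term is a polynomial algebra on classes $x_{j,a}$ for
$0\leq j<a$, with
\[ dx_{j,a}=\sum_{j<l<a}x_{j,l}\,x_{l,a}; \]
see \cite[Section 3.2]{R1} or \cite[Section 5]{DI}. The class $x_{j,a}$ is
usually called $h_{a-j,j}$. It has $s=1$ and $t=2^{j+1}(2^{a-j}-1)\geq2^a$.
It suffices to bound the cohomology, in the given range, of the differential
graded algebra $E$ on the $\nu=\ell(\ell+1)/2$ variables with $a\leq\ell$. We
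extend scalars to $\overline{\F}_2$.

The squares $y_{j,a}=x_{j,a}^2$ are cycles. Let $Q$ be the polynomial ring
that they generate, so that $E$ is free of rank $2^\nu$ over $Q$. Let $Y$ be
the strictly upper triangular matrix with entries $y_{j,a}$. The entries of
$Y^2$ are boundaries in $E$, since
\[ (Y^2)_{j,a}=(dx_{j,a})^2=d(x_{j,a}\,dx_{j,a}). \]

Put $e_a=2^{\min(\gamma,\ell-a)}$. Let $B=E\tens_Q\Kos(y_{j,a}^{e_a})$, using
the Koszul complex on these $\nu$ powers. Then $B$ is free of rank $4^\nu$
over $Q$. Each Koszul generator has either $s\geq2^\gamma$ or
$t\geq2^{\ell+1}$. So $H^*(E)\ra H^*(B)$ is injective in our range, and it is
enough to bound the total dimension of $H^*(B)$.

From now on we ignore the internal degree $t$, and we grade $Q$ by polynomial
degree. Let $\fa\subseteq Q$ be the ideal generated by the entries of $Y^2$
and the powers $y_{j,a}^{e_a}$. Each generator acts on $B$ by a map that is
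$Q$-linearly null-homotopic. The same is therefore true of every homogeneous
element of $\fa$.

For $1\leq k\leq\gamma$, let $\fa_k$ be the ideal generated by those
generators of $\fa$ that have degree at most $2^k$. Let $\delta_k$ be the
dimension of its zero locus. Then $\delta_\gamma=0$. For $k<\gamma$, the
variables with $a\geq\ell-k$ vanish on this locus. The remaining variables
form a square-zero matrix of size $\ell-k$, so
$\delta_k\leq(\ell-k)^2/4$ by Lemma~\ref{le:squarezero}.

We next choose a homogeneous regular sequence $z_1,\ldots,z_\nu$ in $\fa$
such that, for each $k$, the first $\nu-\delta_k$ terms have degree at most
$2^k$. Suppose that $z_1,\ldots,z_i$ have been chosen, and let $k$ be least
such that $i<\nu-\delta_k$. The associated primes of $(z_1,\ldots,z_i)$ have
height $i$. The forms of degree $2^k$ in $\fa_k$ have the same zero locus as
$\fa_k$, so none of these primes contains all of them. As the field is
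infinite, a general such form avoids every one of the primes, and we take it
to be $z_{i+1}$. This construction gives
\[ \log_2\dim Q/(z)=\sum_i\log_2\deg z_i\leq\nu+\sum_{k=1}^{\gamma-1}\delta_k
\leq\nu+\frac{\ell^3-(\ell-\gamma)^3}{12}. \]

Since each $z_i$ acts null-homotopically, $H^*(B)$ is a summand of the
cohomology of $B\tens_Q\Kos(z)$. The sequence $z$ is regular on $B$, so this
complex is quasi-isomorphic to $B/(z)B$. The latter has dimension
$4^\nu\dim Q/(z)$, and $\nu=O(\ell^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:count}(b)]
Write $\Ext(-)$ for $\Ext_{BP_*BP}(BP_*,-)$. The Adams--Novikov spectral
sequence and the inclusion $\Ext(BP_*)/p\subseteq\Ext(BP_*/p)$ give
\[ \rho_\theta(n)\leq\sum_{s\leq n^\theta,\ t\leq2n}\dim\Ext^{s,t}(BP_*/p). \]
Filter $BP_*/p$ by powers of the invariant ideal $(v_1,v_2,\ldots)$, and then
filter each layer by degree. The resulting subquotients are non-negative
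shifts of $\F_p$, one for each monomial in the $v_i$. Only $p^{O(L^2)}$ of
these monomials have degree at most $2n$. By change of rings,
$\Ext(\F_p)=\Ext_P$. Now apply Proposition~\ref{pr:ExtP} with
$\ell=\lfloor\log_p2n\rfloor+1$ and $\gamma=\lfloor\theta L\rfloor+1$.
\end{proof}

Finally, $\Ext^{s,t}(BP_*)$ vanishes for $t<2s$. So $F^{n+1}\pi_k=0$ for
$k\leq n$, which justifies the equality $\rho_1=\rho$ used in the
introduction. The proofs of Theorems~\ref{th:main} and~\ref{th:count} are now
complete.

\section{An application to motivic homotopy groups}
\label{se:motivic}

Take $p=2$, and let $\pi_{k,w}$ be the homotopy groups of the $2$-completed
motivic sphere over $\C$. Here $w$ is the motivic weight. For $k\geq1$,
topological realization gives a map
\[ \psi\colon\pi_{k,w}\ra\pi_k, \]
and a nonzero class is exotic if it lies in the kernel. When $2w\geq k$, the
image of $\psi$ is $F^{2w-k}\pi_k$. This is a consequence of the
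correspondence between the motivic and classical Adams--Novikov spectral
sequences; see \cite{HKO}, \cite[Chapter 6]{I}, and \cite{P}.

It follows that every nonzero class in $\pi_{k,w}$ is exotic when
$w>(k+g(k))/2$. By the nilpotence theorem, this threshold is $k/2+o(k)$. Our
theorem shows that classical elements persist well beyond the line $w=k/2$.

\begin{cor}
\label{co:motivic}
For $1\leq k\leq n$, let $w(k)=\lceil(k+n^{1/5})/2\rceil$. There is a
constant $\delta>0$ such that, for all large $n$,
\[ \sum_{k=1}^n\rank\bigl(\pi_k/\psi(\pi_{k,w(k)})\bigr)\leq
\exp(-\delta\log^3n)\,\rho(n). \]
In particular, there are infinitely many $k$ for which $\pi_{k,w}$ contains a
nonzero class that is not exotic, for some $w\geq(k+k^{1/5})/2$.
\end{cor}

\begin{proof}
Choose $\theta$ with $1/5<\theta<\theta_2$. For large $n$ we have
$2w(k)-k\leq n^{1/5}+2\leq n^\theta$. So the sum is at most $\rho_\theta(n)$,
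and Theorem~\ref{th:main} applies. For each large $n$ we obtain some
$k\leq n$ with $\psi(\pi_{k,w(k)})\neq0$. Such a $k$ satisfies
$k\geq n^{1/5}$, since $F^s\pi_k=0$ for $s>k$. Hence infinitely many values
of $k$ occur.
\end{proof}

\subsection{Future directions}
Two questions are left open by our estimates.

\begin{ques}
Prove that $g(n)\geq n^{1/2-o(1)}$.
\end{ques}

The module $K$ of Section~\ref{se:lower} contains powers of $b_{i,j}$ with
exponent about $p^r$, in degrees about $p^{2r}$. This matches the exponent
$1/2$. Counting cells transfers the number of these classes to the sphere,
but it does not transfer their filtrations. That is why we needed the
comparison with Section~\ref{se:May}.

\begin{ques}
Decide whether $\log_p\rho(n)/(\log_pn)^3$ converges, and whether its limit
is $1/24$.
\end{ques}

\end{document}
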